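\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Hp}{\mathcal{H}_{\mathrm{par}}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sing}{\operatorname{Sing}_\Gamma}

\title{Boundary Regularity for Mean Curvature Flow Without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $m$-dimensional hypersurfaces moving by mean curvature with an arbitrary smooth fixed boundary. Every smooth two-sided initial hypersurface has a standard Brakke flow whose boundary tangent flows are sums of halfplanes. For generic initial hypersurfaces, the boundary singular set has locally finite $(m-1)$-dimensional parabolic Hausdorff measure. The dimension $m-1$ is optimal.
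\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns an $m$-dimensional hypersurface that moves by mean curvature while its boundary $\Gamma$ is held fixed. White~\cite{W21} introduced a class of weak solutions of this problem, the standard Brakke flows with boundary, and showed that they exist for all time. He also showed that they are smooth near $\Gamma$ at every positive time, provided $\Gamma$ lies on the boundary of a strictly mean-convex region containing the surface. Here we assume nothing about the position of $\Gamma$. We do the following.
\begin{enumerate}
\item We construct standard Brakke flows from the level sets of a circle-valued function, and we classify their boundary tangent flows. See \S\S\ref{book-section}--\ref{existence-section}.
\item We prove a tilt estimate near $\Gamma$ that takes the place of convexity. See \S\ref{tilt-section}.
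\item We deduce a bound on the size of the boundary singular set. See \S\S\ref{second-section}--\ref{size-section}.
\item We show that the dimension in that bound cannot be lowered. See \S\ref{example-section}.
\end{enumerate}

A point $(p,t)\in\Gamma\times(0,\infty)$ is {\bf regular} for a flow $M(\cdot)$ if, in a spacetime neighborhood, the flow is a smooth, multiplicity-one flow of embedded hypersurfaces with boundary $\Gamma$. We write $\Sing M(\cdot)$ for the set of the remaining points of $\Gamma\times(0,\infty)$. We write $\Hp^k$ for Hausdorff measure in the metric $\dist(p,p')+|t-t'|^{1/2}$.

Let $M_s$, with $s$ in an open interval, be a smooth family of compact embedded hypersurfaces with boundary $\Gamma$. We call the family {\bf transverse} if its normal velocity with respect to $s$ vanishes nowhere on $M_s\setminus\Gamma$. A hypersurface with boundary $\Gamma$ belongs to a transverse family if and only if it is two-sided.

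\begin{theorem}\label{main-theorem}
Let $N$ be a smooth, closed, $(m+1)$-dimensional Riemannian manifold, where $m\ge1$. Let $\Gamma$ be any smooth, closed, $(m-1)$-dimensional submanifold of $N$, and let $M_s$ be a transverse family with boundary $\Gamma$. Then for each $s$ there is a standard Brakke flow
\[
 t\in[0,\infty)\mapsto M_s(t)
\]
with boundary $\Gamma$, equal for a short time to the classical flow of $M_s$, with the following properties.
\begin{enumerate}
\item\label{main-1} For every $s$, each tangent flow at a point of $\Gamma\times(0,\infty)$ is a non-moving sum of an odd number of halfplanes, counted with multiplicity. The point is regular if and only if that number is one.
\item\label{main-2} For almost every $s$,
\[
 \Hp^{m-1}\bigl(\Sing M_s(\cdot)\cap\{t\le T\}\bigr)<\infty\quad\text{for all $T<\infty$}.
\]
\item\label{main-3} If $m\le3$, then for almost every $s$ the flow $M_s(\cdot)$ is regular along all of $\Gamma$ outside a closed set of times of measure zero.
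\end{enumerate}
\end{theorem}

The theorem also holds in a compact manifold with strictly mean-convex boundary. Indeed, such a manifold extends to a closed one, and flows that start in it stay in it by the maximum principle. In that case the singular set avoids $\partial N$ by \cite[Theorem~17.1]{W21}. Taking a large ball, we see that the theorem holds in $\RR^{m+1}$.

The set $\Gamma\times(0,\infty)$ has parabolic dimension $m+1$, so in~\eqref{main-2} the singular set has codimension at least two. For curves, it is finite on bounded time intervals. For a generic Seifert surface of any knot in $\RR^3$, the set of boundary singular times has locally finite $\Hh^{1/2}$ measure. No assumption is made about interior singularities or about multiplicity.

Without convexity, the singular set need not be empty, because an interior sheet can run into $\Gamma$. In fact, for every $m$ there is a transverse family such that {\bf every} standard flow from {\bf every} member has a boundary singular set of positive $\Hp^{m-1}$ measure (Theorem~\ref{example-theorem}). The flow must also be chosen correctly: some standard flows from two-sided surfaces have a boundary singular set of dimension $m$ (Remark~\ref{crossing-remark}). Finally, \eqref{main-1} is false for one-sided surfaces, since White~\cite{W22} found initial surfaces in $\RR^3$ that must develop a non-orientable boundary shrinker.

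We do not prove that~\eqref{main-2} can be achieved for every $s$, nor that~\eqref{main-3} holds for $m\ge4$. Those questions remain open.

Here is an outline of the proof. The flows lie in the level sets of a circle-valued function $u$ that winds once around $\Gamma$. In polar coordinates about $\Gamma$, the function $u$ has boundary values $b(q,\theta,t)$ that are nondecreasing in the angle $\theta$. The flow $M_s(\cdot)$ can be singular at $(q,t)$ only if $b(q,\cdot,t)=s$ on an interval of length at least $\pi$. Our main estimate (Theorem~\ref{second-theorem}) is
\[
 b(q',\theta-1,t')\le b(q,\theta,t)+C\bigl(\dist(q,q')^2+|t-t'|\bigr).
\]
Thus the levels that are singular somewhere in a parabolic ball of radius $r$ form a set of measure $O(r^2)$, and~\eqref{main-2} follows by counting balls.

The model for Theorem~\ref{main-theorem} is the theorem of Hardt and Simon~\cite{HS} on oriented area-minimizing hypersurfaces. For flows, the closest earlier result is in~\cite{W22}. There White uses an angle function, as in~\cite{HS}, to prove that an orientable shrinker with linear boundary is a halfplane if its singular set has $\Hh^{m-1}$ measure zero. Assertion~\eqref{main-1} needs no hypothesis on the singularities of the shrinker. We know of no earlier bound of the type~\eqref{main-2}. Stone~\cite{St} proved boundary regularity under convexity and Type~I hypotheses. Stuvard and Tonegawa~\cite{ST} constructed Brakke flows with fixed boundary in convex domains, and Gasparetto~\cite{G} proved an $\eps$-regularity theorem at the boundary. Bian, Giga and Mitake~\cite{BGM} defined a level set flow with arbitrary prescribed boundary.

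Several of our tools are adapted from other settings. Multivalued level set functions are used for spirals in~\cite{O,FIM}. The approximation by graphs, and the passage from almost every level set to a Brakke flow, follow Evans and Spruck~\cite{ES1,ES4}. Comparison of curvature with a positive Jacobi field goes back to~\cite{EH}; see also~\cite{CM}. Tilt functions are the basis of the sheeting theorems in~\cite{SS,Be}, and Wang and Zhang~\cite{WZ1,WZ2} design such functions for capillary boundaries and for cones of halfplanes. Ours is designed for a fixed boundary, and we use it pointwise, in the manner of Korevaar~\cite{K}. The final count over a monotone family is as in~\cite{FRS,CMS}.

\section{Notation}\label{notation-section}

Since $\Gamma$ bounds a two-sided hypersurface, its normal bundle is trivial. Given an orthonormal frame of that bundle, the exponential map identifies a neighborhood of $\Gamma$ with $\Gamma\times\{y\in\RR^2:|y|\le 2r_0\}$. We write its points as $(q,y)$, with $y=(r\cos\theta,r\sin\theta)$, and we call $\{r\le r_0\}$ the {\bf tube}. The symbols $\partial_q u$ and $\nabla_y u$ denote the two parts of the gradient in the product metric. Replacing $\Gamma$ by $\Gamma\times S^1$ gives a compact manifold with boundary $\hat N$, on which $(q,r,\theta)$ are coordinates down to $r=0$.

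Let $\bar N=N\times\RR$, with $z$ the coordinate on $\RR$. We call $\bar\Gamma=\Gamma\times\RR$ the {\bf axis}. The metric $g$ agrees with the product metric along $\Gamma$. Hence, if $r_0$ is small, then in the tube
\begin{equation}\label{hessians}
 |\nabla^2y_i|\le C,\qquad \nabla^2 r\ge -Cg,\qquad \tr_P\nabla^2r^2\ge1
\end{equation}
for every hyperplane $P$ tangent to $\bar N$.

Along a smooth mean curvature flow of hypersurfaces in $\bar N$, we let $\nn$ be the unit normal, $A$ the second fundamental form, $H$ the scalar mean curvature, $P$ the tangent plane, and $\partial_t$ the normal time derivative. The Jacobi operator is
\[
 \Ll=\partial_t-\Delta-|A|^2-\operatorname{Ric}(\nn,\nn).
\]
It annihilates $H$ and $\nn\cdot e_z$. For an ambient function $\phi$ and an ambient vectorfield $Y$,
\begin{align}
 (\partial_t-\Delta)\phi&=\phi_t-\tr_P\nabla^2\phi,\label{ambient}\\
 |\Ll(\nn\cdot Y)|&\le|A|\,|\operatorname{Lie}_Yg|+C\|Y\|_{C^2}.\label{almost-killing}
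\end{align}
To see~\eqref{almost-killing}, use $(\partial_t-\Delta)\nn=|A|^2\nn+O(1)$. The only other unbounded term is $-2\sum_i\nabla_i\nn\cdot\nabla_iY$, which pairs $A$ with the symmetric part of $\nabla Y$.

An integral Brakke flow with boundary $\Gamma$ is {\bf standard} if it is unit-regular and has $\Gamma$ as its mod $2$ boundary at almost all times \cite[Definition~13.2]{W21}. We use the following facts, together with the monotonicity formula and the existence of self-similar tangent flows \cite[\S6, \S11]{W21}.
\begin{itemize}
\item[(W1)] A sequence of standard flows with smoothly converging boundaries and locally bounded areas has a subsequence that converges at every time to a standard flow. At almost every time, a further subsequence converges in the varifold sense \cite[Theorems~10.1, 10.2, 13.1]{W21}.
\item[(W2)] Consider a self-similar integral Brakke flow of hypersurfaces in Euclidean space whose boundary is a linear subspace. If its support misses an open halfplane bounded by that subspace, then the flow is a sum of such halfplanes \cite[Theorem~15.1]{W21}. If the flow is standard, their number is odd.
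\item[(W3)] A boundary point of a standard flow is regular if a tangent flow there lies in a wedge of angle less than $\pi$ \cite[Theorem~16.2]{W21}.
\item[(W4)] Suppose a flow is smooth for $t<T$ and has a multiplicity-one halfplane as a tangent flow at a boundary point $(p,T)$. Then it is smooth near $p$ up to time $T$ \cite{W05}.
\end{itemize}

\section{Open Books}\label{book-section}

\begin{definition}
An {\bf open book} is a smooth map $u:\hat N\to\RR/\ZZ$ that lifts in the tube to a real function of $(q,r,\theta)$, $\theta\in\RR$, such that
\[
 u(q,r,\theta+2\pi)=u(q,r,\theta)+1,\qquad u_\theta(q,0,\theta)>0.
\]
Its level sets are its {\bf pages}. Near $\Gamma$, each page is a smooth hypersurface of $N$ with boundary $\Gamma$. The open book is {\bf compatible} if the mean curvature of every page vanishes along $\Gamma$.
\end{definition}

In the tube, $u$ always denotes the lift.

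\begin{lemma}\label{book-lemma}
Let $M_s$ be a transverse family defined near $s=0$. Then there are $t_*>0$, $s_0>0$, a normal frame, and a compatible open book $u_0$ with the following property. If $|s|\le4s_0$, then $s$ is a regular value of $u_0$, and the page $\{u_0=s\}$ is the classical flow of $M_s$ at time $t_*$.
\end{lemma}

\begin{proof}
For small $|s|$, the classical flows exist on a common interval $[0,t_*]$ and depend smoothly on $s$. Let $M_s'$ be the surfaces at time $t_*$. Their mean curvature vanishes along $\Gamma$ because $\Gamma$ does not move. The normal variation with respect to $s$ solves the Jacobi equation, vanishes on $\Gamma$, and is initially positive off $\Gamma$. By the strong maximum principle and the Hopf lemma, it is at least $c\dist(\cdot,\Gamma)$ at time $t_*$.

Use the inward conormal and the normal of $M_0'$ as the frame. For small $s_1$, the $M_s'$ with $|s|\le s_1$ foliate a collar in $\hat N$, and their boundary angles increase with $s$ at a positive rate. Let $u_0=s$ on this collar. By a partition of unity, extend $u_0$ to an open book with values in $(s_1,1-s_1)$ off the collar.

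Let $\chi$ be a cutoff function equal to $1$ near $r=0$. Adding $\chi(r)\,r\,a(q,\theta)$ to $u_0$ changes the mean curvature of the pages at $r=0$ by $\pm2a/\partial_\theta u_0$. Choose $a$ to make that mean curvature zero. Then $a=0$ on the collar. If $\chi$ has small support, then $u_0$ changes by less than $s_1/2$, so the pages with $|s|<s_1/2$ are unchanged.
\end{proof}

Theorem~\ref{main-theorem} is local in $s$, and we may begin each flow with the classical flow on $[0,t_*]$. Thus we assume from now on that $M_s=\{u_0=s\}$ with $u_0$ as in Lemma~\ref{book-lemma}, and we prove the theorem for $|s|\le s_0$.

\section{The Regularized Flow}\label{regularized-section}

For $0<\eps\le1$, the {\bf graph} of an open book $u$ is the closure of
\[
 \{(x,z):x\notin\Gamma,\ u(x)=\eps z \bmod 1\}.
\]
It is a smooth hypersurface in $\bar N$ with boundary $\bar\Gamma$, since near the axis we can solve for $\theta$ as a function of $(q,r,z)$. It is periodic in $z$, with compact quotient. We orient it by
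\[
 \nn=w\,(\nabla u,-\eps),\qquad w=(|\nabla u|^2+\eps^2)^{-1/2}.
\]
On the axis, $w=0$ and $\nn=(-\sin\theta,\cos\theta)$ lies in the $y$-plane. The graph moves by mean curvature when
\begin{equation}\label{pde}
 u_t=\Delta u-\frac{\nabla^2u(\nabla u,\nabla u)}{|\nabla u|^2+\eps^2},
\end{equation}
and then $|H|=w|u_t|$ and $\Ll w=0$.

For $u=u_0$, the right side of~\eqref{pde} is bounded independently of $\eps$. Away from $\Gamma$ this is clear. Near $\Gamma$ it is at most
\[
 |\nabla u_0|\,|H_{\mathrm{page}}|+|\nabla^2u_0|/|\nabla u_0|^2,
\]
and we have $|\nabla u_0|\asymp1/r$, $|\nabla^2u_0|\le C/r^2$, and $|H_{\mathrm{page}}|\le Cr$.

In particular, the graph of $u_0$ has $H=0$ on the axis. So it has a classical flow $G^\eps(t)$ with boundary $\bar\Gamma$ whose curvature is continuous down to $t=0$. Let $[0,T_\eps)$ be the maximal interval on which this flow exists and is the graph of an open book $u^\eps(\cdot,t)$.

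From now on we fix $T<\infty$ and consider times $t\le T$. Constants may depend on $N$, $\Gamma$, $u_0$ and $T$, but not on $\eps$ unless we say so.

\begin{theorem}\label{lipschitz-theorem}
There is an $L\ge1$ such that for $t<T_\eps$,
\[
 |H|\le Lw,\qquad \dist(\cdot,\Gamma)\le Lw,\qquad |u^\eps_t|\le L,
\]
and, in the tube,
\[
 |\partial_qu^\eps|+r|\nabla_yu^\eps|\le L.
\]
\end{theorem}

\begin{proof}
The functions $H$ and $w$ solve the Jacobi equation and vanish on the axis, and initially $|H|\le Cw$. So $|H|\le Cw$ at all times, that is, $|u_t^\eps|\le C$.

Let $\rho$ be a smooth positive function on $N\setminus\Gamma$ equal to $r+ar^2$ near $\Gamma$. If $a$ is large, then~\eqref{hessians} gives $\tr_P\nabla^2\rho\ge1$ near $\Gamma$. Hence, everywhere,
\begin{equation}\label{rho}
 \Ll\rho\le-1-\rho|A|^2+C\rho.
\end{equation}

For a vector $v$ tangent to $\Gamma$, let $\bar v=(v,0)$ in the coordinates $(q,y)$. Let $\chi(r)$ be a cutoff function equal to $1$ on the tube, and put
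\[
 F=\chi\max\{\nn\cdot\bar v: v\in T_q\Gamma,\ |v|\le1\}=\chi\,w\,|\partial_qu^\eps|.
\]
Given a point of the flow lying over $q_0\in\Gamma$, extend a maximizing $v$ to a vectorfield on $\Gamma$ with $|v|\le1$, $\nabla v(q_0)=0$, and $\|v\|_{C^2}\le C$. Let $Y=\chi\bar v$. Then $\nn\cdot Y\le F$, with equality at the given point. The metric is a product along $\Gamma$ and the flow of $\bar v$ preserves $y$. Therefore $\operatorname{Lie}_Yg$ vanishes at $(q_0,0)$, and it is $O(r)$ at the given point. There, by~\eqref{almost-killing},
\[
 \Ll(\nn\cdot Y)\le C(1+\rho|A|)\le C'(1+\rho|A|^2).
\]
By~\eqref{rho}, $e^{-C''t}(F+C'\rho)$ is a subsolution of $\Ll$ in the barrier sense for a suitable $C''$. It vanishes on the axis and is initially at most $Cw$. Hence $F+\rho\le Cw$ for $t\le T$. This gives the remaining estimates.
\end{proof}

\section{Boundary Values}\label{boundary-section}

Theorem~\ref{lipschitz-theorem} gives no modulus of continuity in $r$ at $r=0$. We obtain one from the following form of the convex hull property. Recall that $\theta$ ranges over $\RR$.

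\begin{lemma}\label{cap-lemma}
There are constants $C_1$ and $d_0>0$ with the following property. Let $0<R\le d\le d_0$ and $d^2\le t_0<T_\eps$. Let $a\in\RR$, $c\ge-R$, and
\begin{gather*}
 W=\{(q,t):t\le t_0,\ \dist(q,q_0)^2+t_0-t\le d^2\},\\
 f=r\cos(\theta-a)+\kappa r^2,\qquad \kappa=C_1(1+R/d^2).
\end{gather*}
Assume $\kappa R\le1$. Let $\Omega$ be a compact subset of $W\times[0,R]\times\RR$, and let $\partial\Omega$ be its boundary in $W\times\RR^2$. If $u^\eps\le\sigma$ on $\partial\Omega\cap\{f>c\}$, then $u^\eps\le\sigma+\eps d$ at the points of $\Omega\cap\{f>c\}$ over $(q_0,t_0)$. The same holds for $-u^\eps$.
\end{lemma}

\begin{proof}
Suppose $u^\eps=\eps z_0>\sigma+\eps d$ at such a point. Let
\[
 \varpi=\dist(q,q_0)^2+(z-z_0)^2+t_0-t,\qquad \Psi=f-3R\varpi/d^2.
\]
Maximize $\Psi$ over the part of the graph $\{u^\eps=\eps z\}$ that lies over $\Omega$ and has $\varpi\le d^2$. The maximum exceeds $c$. On this set $u^\eps>\sigma$, so the maximum is not attained over $\partial\Omega$. Nor is it attained where $\varpi=d^2$, since there $\Psi\le2R-3R\le c$. Thus $(\partial_t-\Delta)\Psi\ge0$ at the maximum point. But by~\eqref{hessians} and~\eqref{ambient},
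\[
 (\partial_t-\Delta)\Psi\le C(1+R/d^2)-\kappa,
\]
which is negative if $C_1$ is large.
\end{proof}

Let $b^\eps(q,\theta,t)=u^\eps(q,0,\theta,t)$. This function is increasing in $\theta$.

\begin{theorem}\label{holder-theorem}
For $t<T_\eps$, we have $|u^\eps(q,r,\theta,t)-b^\eps(q,\theta,t)|\le Cr^{1/3}$.
\end{theorem}

\begin{proof}
It suffices to treat $r=d^3$ with $d$ small. If $t<d^2$, the estimate follows from the bound on $u_t^\eps$ and the smoothness of $u_0$. Otherwise, let $R=d^2$ and consider $v(r,\theta)=u^\eps(q,r,\theta,t)$ on the strip $[0,R]\times\RR$. Now $\kappa=2C_1$. Apply Lemma~\ref{cap-lemma} to sets $W\times D$, using the Lipschitz bounds in $q$ and $t$. We get a constant $C_2$ such that, for compact $D$ and $c\ge -R$,
\begin{equation}\label{slice}
 v\le\sigma\text{ on }\partial D\cap\{f>c\}\quad\Longrightarrow\quad v\le\sigma+C_2d\text{ on }D\cap\{f>c\}.
\end{equation}
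The same holds for $-v$.

Let $x=(d^3,\theta_1)$. We show that $v(0,\theta_1)\ge v(x)-Cd$. The opposite inequality follows by considering $-v(r,-\theta)$.

Let $\sigma=v(x)-2C_2d$, and let $D$ be the component of $\{v>\sigma\}$ containing $x$. We claim that the interval $\theta(D)$ has length at least $\pi-8d$. If not, then $D$ misses $\{r=0\}$, because $v(0,\cdot)$ is increasing. Also, we can choose $a$ so that $\cos(\theta-a)\le-\sin4d$ on $D$. Then $f\le-2Rd$ on $\overline D\cap\{r=R\}$, whereas $f(x)\ge-Rd$. At all other boundary points of $\overline D$ we have $v=\sigma$. Now~\eqref{slice} with $c=-2Rd$ gives $v(x)\le\sigma+C_2d$, a contradiction. This proves the claim.

Take a path in $D$ through $x$ along which $\theta$ sweeps out an interval of length at least $\pi-9d$. At the two extreme values of $\theta$, attach arcs of angle $10d$ with $r$ constant. Since $|v_\theta|\le L$, we have $v\ge\sigma':=\sigma-10Ld$ on the resulting set. It contains a path that joins the sides $\theta=a\pm(\pi/2+d)$ of a rectangle
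\[
 [0,R]\times[a-\pi/2-d,\,a+\pi/2+d],\qquad\text{where }|\theta_1-a|<\pi/2.
\]

If $v(0,\theta_1)\ge\sigma'$, we are done. Otherwise, let $D'$ be the component of $\{v<\sigma'\}$ in the rectangle that contains $(0,\theta_1)$. The path prevents $D'$ from reaching $\{r=R\}$. On the other three sides of the rectangle, $f\le0$. Thus $v=\sigma'$ on $\partial\overline{D'}\cap\{f>0\}$. By~\eqref{slice} for $-v$ with $c=0$, we get $v(r,\theta_1)\ge\sigma'-C_2d$ for small $r>0$. Now let $r\to0$.
\end{proof}

For a point $Z=(q_0,z_0,t_0)$ of the axis in spacetime, let
\[
 Q_R=Q_R(Z)=\{|y|^2+\dist(q,q_0)^2+(z-z_0)^2\le R^2,\ t_0-R^2\le t\le t_0\}.
\]

\begin{corollary}\label{wedge-corollary}
There are $\alpha>0$ and $R_0>0$ with the following property. For each $Z$ with $t_0\le T_\eps$, there is a $\theta_*$ such that the flow $G^\eps$ in $Q_{R_0}(Z)$ misses the wedge $\{r>0,\ |\theta-\theta_*|\le\alpha\}$.
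\end{corollary}

\begin{proof}
If $T_\eps\le T$, then $u^\eps$ extends continuously to time $T_\eps$. Choose $\theta_*$ with $b^\eps(q_0,\theta_*,t_0)=\eps z_0+\frac12$, and let $\alpha=1/(8L)$. If $R_0$ is small, Theorems~\ref{lipschitz-theorem} and~\ref{holder-theorem} show that $u^\eps-\eps z\in[\frac18,\frac78]$ in the wedge.
\end{proof}

\section{Existence and Tangent Flows}\label{existence-section}

\begin{theorem}
$T_\eps=\infty$.
\end{theorem}

\begin{proof}
Suppose $T_\eps\le T$. Away from $\Gamma$, the gradient bound makes~\eqref{pde} uniformly parabolic, so $u^\eps$ is smooth there up to time $T_\eps$. Consider a tangent flow at a point $Z=(q_0,z_0,T_\eps)$ of the axis. By Corollary~\ref{wedge-corollary} and (W2), it is a sum of an odd number of halfplanes, at angles in $(\theta_*-2\pi,\theta_*)$. Suppose there are at least three. Then two of these angles, possibly equal, differ by less than $\pi$.

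Near $Z$, in the region $\theta_*-2\pi<\theta<\theta_*$, the surface $G^\eps(t)$ is the set $\{u^\eps=\eps z\}$. The unit vectorfield $\xi=w(\nabla u^\eps,-\eps)$ satisfies $|\operatorname{div}\xi|=|H|\le L/\eps$. Let $B$ be an open prism in this region. The divergence theorem for $\operatorname{sign}(\eps z-u^\eps)\,\xi$ gives
\[
 2\area(G^\eps(t)\cap B)\le\area(\partial B)+L\eps^{-1}\operatorname{vol}(B).
\]
The volume term disappears in the blow-up. Take $B$ to be the product of a triangle in the $y$-plane and a cube, and let the cube become large. We find that the rays of the tangent flow, counted with multiplicity, have total length inside the triangle at most half its perimeter.

Now consider the triangle spanned by unit segments of the two chosen rays. Its perimeter is less than $4$. Enlarge it slightly, keeping a vertex at the origin, so that it contains those segments in its interior except for that vertex. This is a contradiction.

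Thus the tangent flow is a single halfplane. By (W4), $G^\eps(t)$ is smooth and embedded up to time $T_\eps$. The bound $\dist(\cdot,\Gamma)\le Lw$ shows that $G^\eps(T_\eps)$ is the graph of an open book. That is an open condition, so the flow continues, contrary to the definition of $T_\eps$.
\end{proof}

\begin{lemma}\label{area-lemma}
For each $\ell$, there is a $C$ such that
\[
 \area\bigl(G^\eps(t)\cap\{|z-s/\eps|\le\ell\}\bigr)\le C
\]
for $|s|\le3s_0$, $t\le T$, and all small $\eps$.
\end{lemma}

\begin{proof}
Let $\phi=(\ell^2+2T+1-(z-s/\eps)^2-2t)_+^3$. Then $\phi_t-\tr_P\nabla^2\phi\le0$, and $\nabla\phi$ is tangent to the axis. So $\int_{G^\eps(t)}\phi$ is nonincreasing. At time $0$ it is bounded, because $G^\eps(0)-(s/\eps)e_z$ converges smoothly on compact sets to $M_s\times\RR$, uniformly in $s$.
\end{proof}

By Theorems~\ref{lipschitz-theorem} and~\ref{holder-theorem}, the $u^\eps$ are equicontinuous on $\hat N\times[0,T]$ for each $T$. Fix a sequence $\eps\to0$ along which they converge locally uniformly to a limit $u$. Let $b(q,\theta,t)=u(q,0,\theta,t)$. For $t\le T$, the function $b$ is $L$-Lipschitz in each variable. It is nondecreasing in $\theta$ and increases by $1$ over each period. Hence
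\[
 I_s(q,t)=\{\theta:b(q,\theta,t)=s\}
\]
is a compact interval of length less than $2\pi$. Let
\[
 \mathcal S_s=\{(q,t):I_s(q,t)\text{ has length at least }\pi\}.
\]

\begin{theorem}\label{existence-theorem}
For each $|s|\le s_0$, there is a standard Brakke flow $M_s(\cdot)$ with boundary $\Gamma$ that agrees with the classical flow of $M_s$ for a short time and is supported in $\Gamma\cup\{u=s\}$. Assertion~\eqref{main-1} of Theorem~\ref{main-theorem} holds for it, and
\[
 \Sing M_s(\cdot)\subset\mathcal S_s.
\]
\end{theorem}

\begin{proof}
First suppose that $\{u=s\}$ has measure zero in spacetime. This excludes only countably many $s$. By Lemma~\ref{area-lemma} and (W1), a subsequence of the flows $G^\eps(\cdot)-(s/\eps)e_z$ converges to a standard flow $\mathcal M(\cdot)$ with boundary $\bar\Gamma$. Its support lies over $\Gamma\cup\{u=s\}$. The initial surfaces converge smoothly to $M_s\times\RR$. So, by local regularity~\cite{W05}, $\mathcal M(\cdot)$ is the classical flow of $M_s\times\RR$ for a short time, which can be taken independent of $s$.

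The integral of $|\nn\cdot e_z|$ over $G^\eps(t)\cap\{|z-s/\eps|\le\ell\}$ is the volume of $\{|u^\eps(\cdot,t)-s|\le\eps\ell\}$. This tends to zero for almost every $t$. By (W1), $e_z$ is tangent to $\mathcal M(t)$ almost everywhere, for almost every $t$. The mean curvature of $\mathcal M(t)$ is normal to $\mathcal M(t)$, and its conormal is normal to the axis \cite[\S4]{W21}. So the first variation formula for the vectorfield $\phi e_z$ gives $\int\partial_z\phi\,d\mathcal M(t)=0$ for every test function $\phi$. Thus $\mathcal M(t)$ is a product with $\RR$ for almost every $t$. As in \cite[8.9]{I} and the proof of \cite[Theorem~14.1]{W21}, it descends to a standard flow $M_s(\cdot)$ in $N$.

For each of the remaining $s$, use (W1) to take a limit of flows $M_{s_i}(\cdot)$ with $s_i\to s$.

Since $u$ is continuous on $\hat N\times[0,\infty)$, every tangent flow of $M_s(\cdot)$ at $(q,t)$ lies in the sector $\{\theta\in I_s(q,t)\}$. That sector misses a halfplane, so (W2) and unit-regularity give Assertion~\eqref{main-1}. If $(q,t)\notin\mathcal S_s$, then the sector lies in a wedge of angle less than $\pi$, and $(q,t)$ is regular by (W3).
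\end{proof}

\section{A Tilt Estimate}\label{tilt-section}

Fix $\tau\in(0,T)$. From now on, constants may also depend on $\tau$, and $\eps$ is small.

\begin{theorem}\label{tilt-theorem}
For every $k>0$, there are $C$ and $r_k>0$ such that
\[
 |\partial_qu^\eps|\le k|\nabla_yu^\eps|+Cr
\]
wherever $0<r\le r_k$, $|u^\eps|\le3s_0$, and $\tau\le t\le T$.
\end{theorem}

The proof uses the fact that, by Corollary~\ref{wedge-corollary}, the normals along the axis omit an arc of the equator. The complement in $S^2$ of a proper arc of the equator strictly contains a hemisphere, so its first eigenvalue is less than $2$. This leads to a strict subsolution of the Jacobi equation wherever $H$ is small compared with $|A|$. Where $H$ is not small, we use $|H|\le Lw$ instead.

Throughout this section, $Z=(q_0,z_0,t_0)$ is a point of the axis with $|\eps z_0|\le3s_0$ and $\tau\le t_0\le T$. We assume $R_0^2\le\tau/2$. All suprema are over points of the flow $G^\eps$, and all constants are independent of $Z$.

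Use normal coordinates on $\Gamma$ at $q_0$, and write $x=(y,x'')$ with $x''=(q-q_0,z-z_0)\in\RR^m$. Rotate the $y$-plane so that $\theta_*=\pi$. Apply the Gram--Schmidt process to the coordinate vectorfields, starting with $\partial_{y_1}$ and $\partial_{y_2}$. Let $n=(n',n'')\in\RR^2\times\RR^m$ be the components of $\nn$ in the resulting frame, and put
\[
 \mu=|n''|,\qquad \zeta=1+n_2.
\]
Off the axis, $\mu\ge\eps w>0$. By Theorem~\ref{lipschitz-theorem} and~\eqref{almost-killing},
\begin{equation}\label{components}
 \mu\le Cw,\qquad \Ll n_i=O(|A|+1),\qquad \nabla n=\pm A+O(1).
\end{equation}
By Corollary~\ref{wedge-corollary}, in $Q_{R_0}$ we have
\begin{equation}\label{sector}
 \begin{gathered}
 y_1\ge-|y_2|\cot\alpha\quad\text{on the flow},\\
 \mu=0\quad\text{and}\quad\zeta\ge1-\cos\alpha\quad\text{on the axis}.
 \end{gathered}
\end{equation}

The first lemma is an instance of the pigeonhole argument of~\cite{CHN}.

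\begin{lemma}\label{good-lemma}
There is an integer $K$ with the following property. Call $R$ {\bf $\delta$-good} if there are unit vectors $\nu_1,\dots,\nu_K\in\RR^2$ such that the flow in $Q_R$ lies in $\bigcup_i\{|\nu_i\cdot y|\le\delta R\}$. Then, for each $\delta>0$ and $\vartheta\in(0,1)$, the number of $j\ge0$ for which $\vartheta^jR_0$ is not $\delta$-good is bounded independently of $Z$ and $\eps$.
\end{lemma}

\begin{proof}
Let $\Theta(R)$ be the localized Gaussian density ratio of the flow at $Z$ and scale $R$. Since $Z$ lies on the smooth boundary, the boundary term in the monotonicity formula contributes $O(1)$ to $d\Theta/dR$. So by Lemma~\ref{area-lemma} there is a $C$ such that $\Theta(R)+CR$ is nondecreasing and at most $C$. Let $K\ge2C$.

Suppose the assertion fails. Then there are $\eps_i$, $Z_i$, and scales $R_i$ that are not $\delta$-good, such that $iR_i\to0$ and $\Theta(iR_i)-\Theta(R_i/i)\to0$. After dilation by $1/R_i$, a subsequence of the flows converges for $t<0$ to a flow with linear boundary and constant Gaussian density ratio. The limit is therefore self-similar. It misses a wedge, so by (W2) it is a sum of at most $K$ halfplanes.

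By monotonicity, any point of the dilated flows in $Q_1$ at distance at least $\delta$ from those halfplanes would force a definite amount of area away from them at a slightly earlier time. Thus $R_i$ is $\delta$-good for large $i$, a contradiction.
\end{proof}

The next lemma controls $w$ at points whose normal is near the omitted arc.

\begin{lemma}\label{gap-lemma}
There are $\zeta_0\in(0,1-\cos\alpha)$, $\mu_1>0$, $\vartheta\in(0,1)$, and $C$ with the following property. If $0<\mu_2\le\mu_1$ and $R$ is small, then
\[
 \sup_{Q_{\vartheta R}\cap\{\zeta\le\zeta_0\}}\frac1w\le C\Bigl(R+\sup_{Q_R\cap\{\mu\ge\mu_2\}}\frac1w\Bigr).
\]
\end{lemma}

\begin{proof}
Let $S$ be a small fixed multiple of $R$, and put $\hat x=x/S$ and $\hat t=(t-t_0)/S^2$. With $a_0=2\cot^2\alpha+1$ and $\eta=1/(8m+4)$, define
\[
 \Phi=(1-\hat y_1)^2-\tfrac12-a_0\hat y_2^2-\eta(|\hat x''|^2-\hat t).
\]
At points of the flow with $\hat y_1\le1$, \eqref{sector} gives
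\[
 \Phi\le\tfrac32-\hat y_2^2-\eta(|\hat x''|^2+|\hat t|).
\]
Also, $\Phi\le-\frac12$ where $\hat y_1=1$. So if $S/R$ is small enough, the part of the flow in $Q_R$ where $\Phi\ge-\frac14$ and $\hat y_1\le1$ lies in $Q_{R/2}\cap\{\hat y_1<1\}$. Call this part $D$.

Let $\zeta_1=\min\{1-\cos\alpha,\,1/(8+8a_0)\}$. Since $n_1^2\le1-n_2^2\le2\zeta$, at points of $D$ with $\zeta\le\zeta_1$ we have
\begin{equation}\label{Phi}
 S^2(\Delta-\partial_t)\Phi\ge2-4\zeta-4a_0\zeta-(2m+1)\eta-O(S)\ge1.
\end{equation}
If $\mu\le\frac12$, the tangential parts of the last $m$ frame vectors form a uniformly independent basis of a hyperplane in $P$. Hence $\nabla n''$ controls all entries of $A$ except one diagonal entry, and the trace $H$ controls that one. Thus
\begin{equation}\label{trace}
 |\nabla n''|^2\ge c|A|^2-C(H^2+1).
\end{equation}

Let $a_1=2/\zeta_1$, let $a_2\ge1$ be a large constant, let $\mu_1=(4a_2)^{-1/2}$, and consider
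\[
 F=\Phi-a_1\zeta+a_2\mu^2\qquad\text{on }D\cap\{\mu\le\mu_2\}.
\]
We have $F\le2$. Where $F>0$, we have $\Phi>-\frac14$ and $\zeta<\zeta_1$. On the axis, $F<0$. By~\eqref{components}, \eqref{Phi}, and~\eqref{trace}, wherever $F>0$,
\begin{align*}
 \Ll F&\le-S^{-2}+(a_1+2)|A|^2-2a_2|\nabla n''|^2+Ca_2(|A|+1)\\
 &\le-S^{-2}+C(H^2+1),
\end{align*}
provided $a_2$ is large enough.

Consider a point where $F/w$ has a positive maximum. Either $\mu=\mu_2$ there, or $\Ll F\ge0$ there. In the second case $S^{-2}\le C(w^2+1)$, so $1/w\le CS$ if $S$ is small. In both cases, $\max F/w$ is bounded by the right side of the asserted inequality. Finally, $F\ge\frac18$ at points where $\Phi\ge\frac14$ and $\zeta\le\zeta_0:=1/(8a_1)$. Since $\Phi=\frac12$ at $Z$, the lemma follows.
\end{proof}

Choose closed arcs $J_0,\dots,J_{2K}$ in
\[
 \{(\xi_1,\xi_2)\in S^1:1+\xi_2\le\zeta_0/2\},
\]
and choose $\gamma>0$ so that their mutual distances exceed $2\gamma$.

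\begin{lemma}\label{function-lemma}
There is a $\beta\in(0,1)$ such that, for every sufficiently small $\mu_0>0$, there are continuous functions $f_0,\dots,f_{2K}$ of $n$, smooth where $\mu>0$, with the following properties.
\begin{enumerate}
\item\label{f-1} $f_j\le2$, and $f_j\ge\frac12(\mu-\mu_0)$ where $\mu\ge\mu_0$.
\item\label{f-2} If $n'$ is not a positive multiple of a point of $J_j$, then $f_j$ lies between $\frac12(\mu-\mu_0)$ and $\frac32(\mu-\mu_0)$.
\item\label{f-3} $\Ll f_j\le-\beta|A|^2+C(H^2+1)$ off the axis.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_j\ge0$ be a smooth function on the equator of $S^2$, supported in $J_j$, with integral $4\pi$. On the upper hemisphere, solve
\[
 \Delta_{S^2} h+2h=4,\qquad h=g_j\text{ on the equator}.
\]
This is possible by the Fredholm alternative: the kernel is spanned by $\xi_3$, and the solvability condition is $\int g_j=4\int\xi_3=4\pi$. Extend $h$ smoothly to $S^2$, and then to $\RR^3$ as a $1$-homogeneous function. Let
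\[
 \Phi(\xi)=\xi_3+\beta h(\xi),\qquad f=f_j=\Phi(n',\mu-\mu_0).
\]
For small $\beta$ we have $\frac12\le\partial_3\Phi\le\frac32$. Integrating from the plane $\xi_3=0$ gives~\eqref{f-1} and~\eqref{f-2}.

Regard $f$ as a function on $\RR^{m+2}$. By homogeneity, $Df\cdot n-f=O(\mu_0)$. So~\eqref{components} and the chain rule give
\begin{equation}\label{chain}
 \Ll f\le-\sum_iD^2f(\nabla_in,\nabla_in)+C\mu_0|A|^2+C(|A|+1).
\end{equation}
Let $\Pi$ be the orthogonal projection onto $\RR^2\oplus\RR n''\cong\RR^3$. Then
\[
 D^2f(V,V)=\beta D^2h(\Pi V,\Pi V)+\frac{\partial_3\Phi}{\mu}|\Pi^\perp V|^2.
\]
Here $D^2h$ is evaluated at $\xi-\mu_0e_3$, where $\xi=(n',\mu)\in S^2$. Evaluating it at $\xi$ instead costs $O(\mu_0)$.

The tangent plane $P\cong n^\perp$ is the sum of $T_\xi S^2$ and the range of $\Pi^\perp$. Let $A_0$ be the tracefree part of the restriction of $A$ to $T_\xi S^2$, and let
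\[
 E=|\Pi^\perp\nabla n|+|H|+1.
\]
Since $A$ is symmetric and has trace $\pm H$, we have $A=A_0+O(E)$. Since $A_0$ is a tracefree symmetric $2\times2$ matrix, $A_0^2=\frac12|A_0|^2I$. The trace of $D^2h$ on $T_\xi S^2$ is $\Delta_{S^2} h+2h=4$. Therefore
\begin{align*}
 \sum_iD^2f(\nabla_in,\nabla_in)\ge{}&2\beta|A_0|^2-C\beta(|A_0|E+E^2)+\tfrac16E^2\\
 &-C\mu_0|A|^2-C(H^2+1).
\end{align*}
If $\beta$ is small, the terms on the first line add up to at least $\frac32\beta|A|^2$. If $\mu_0$ is small compared with $\beta$, then~\eqref{f-3} follows from~\eqref{chain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tilt-theorem}]
Fix $\mu_0\le\mu_1/2$ small enough for Lemma~\ref{function-lemma}, and small compared with $k$ and $\zeta_0$. Let $p=1+\beta/2$ and
\[
 \Lambda(R)=\sup_{Q_R}\frac{(\mu-\mu_0)_+^p}{w}.
\]
By~\eqref{components}, $\Lambda\le C$. We will prove that
\begin{equation}\label{linear}
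 \Lambda(R)\le CR.
\end{equation}
This implies the theorem. Indeed, consider a point of the graph at distance $r$ from the axis, and let $Z$ be the nearest point of the axis. If $\mu\le2\mu_0$ and $r$ is small, then $|\partial_qu^\eps|\le C(\mu_0+r)|\nabla_yu^\eps|\le k|\nabla_yu^\eps|$. If $\mu\ge2\mu_0$, then~\eqref{linear} gives $|\nabla u^\eps|\le1/w\le Cr$.

Let $R$ be small and $\delta$-good, where $\delta$ will be chosen below. Among the $2K+1$ arcs, there is one, $J_j$, at distance at least $\gamma$ from all the vectors $\pm\nu_i$. Let $f=f_j$. By~\eqref{sector} and Lemma~\ref{function-lemma}\eqref{f-2}, $f<0$ on the axis. Where $f>0$, either $\mu>\mu_0$ or $n'/|n'|\in J_j$. Hence
\begin{equation}\label{transverse}
 1-(n'\cdot\nu_i)^2\ge c_1>0\qquad\text{on $\{f>0\}$, for all $i$}.
\end{equation}
Moreover, where $f>0$, either $f\le C(\mu-\mu_0)$ or $\zeta\le\zeta_0$. Lemma~\ref{gap-lemma} with $\mu_2=2\mu_0$, together with $\mu\le Cw$, now gives
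\begin{equation}\label{start}
 \frac{f^p}{w}\le C_3(\Lambda(R)+R)\quad\text{and}\quad w\ge c
 \qquad\text{on }Q_{\vartheta R}\cap\{f>0\}.
\end{equation}

Let $\chi\ge0$ be a smooth function on $\RR$ such that $\chi$ and $\chi'$ are bounded, $\chi''\ge1$ on $[-1,1]$, and $\chi''\ge-c_1/(2K)$ everywhere. Put
\[
 \phi_0=\eta\sum_{i=1}^K\chi\Bigl(\frac{\nu_i\cdot y}{\delta R}\Bigr),\qquad
 \phi=\phi_0-a\,\frac{|x|^2+t_0-t}{(\vartheta R)^2}.
\]
At each point of the flow in $Q_R$, at least one of the arguments of $\chi$ lies in $[-1,1]$. So by~\eqref{transverse}, on $\{f>0\}$,
\[
 (\Delta-\partial_t)\phi_0\ge\frac{\eta c_1}{4(\delta R)^2},\qquad |\nabla\phi_0|^2\le\frac{C\eta^2}{(\delta R)^2}.
\]
Fix $\eta$ so small that $\phi_0\le1$ and that the first quantity is at least twice $2|\nabla\phi_0|^2/(p-1)$. Then, for any $a$, we can choose $\delta$ so small that
\begin{equation}\label{weight}
 (\Delta-\partial_t)\phi-\frac{|\nabla\phi|^2}{p-1}\ge R^{-2}
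 \qquad\text{on }Q_{\vartheta R}\cap\{f>0\}.
\end{equation}

Consider the maximum of $e^\phi f_+^p/w$ on $Q_{\vartheta R}$, and suppose it is positive. If it is attained on the parabolic boundary, then by~\eqref{start} it is at most $e^{1-a}C_3(\Lambda(R)+R)$. Otherwise, at the maximum point we have $\nabla\log w=p\nabla\log f+\nabla\phi$ and
\begin{align*}
 0\le{}&p\,\frac{\Ll f}{f}+(p-1)(|A|^2+C)+(\partial_t-\Delta)\phi\\
 &+p|\nabla\log f|^2-|p\nabla\log f+\nabla\phi|^2.
\end{align*}
The second line is at most $|\nabla\phi|^2/(p-1)$. By Lemma~\ref{function-lemma} and the choice of $p$, the terms in $|A|^2$ have a nonpositive sum. So~\eqref{weight}, \eqref{start}, and $|H|\le Lw$ give
\[
 R^{-2}\le C(H^2+1)/f\le Cw^2/f.
\]
Thus $f^p/w\le CR$ at the maximum point.

Let $\vartheta_1=\vartheta/2$. On $Q_{\vartheta_1R}$ we have $\phi\ge-a/2$. Using Lemma~\ref{function-lemma}\eqref{f-1}, we conclude that
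\[
 \Lambda(\vartheta_1R)\le2^pe^{1-a/2}C_3\,\Lambda(R)+Ce^{a/2}R.
\]
Fix $a$ so that the coefficient of $\Lambda(R)$ is at most $\vartheta_1^2$. This determines $\delta$.

Now let $\lambda_i=\Lambda(\vartheta_1^iR_0)/(\vartheta_1^iR_0)$. Always $\lambda_{i+1}\le\lambda_i/\vartheta_1$. By Lemma~\ref{good-lemma}, $\lambda_{i+1}\le\vartheta_1\lambda_i+C$ for all but a bounded number of $i$. Hence the $\lambda_i$ are bounded, which is~\eqref{linear}.
\end{proof}

\section{A Quadratic Estimate for the Boundary Values}\label{second-section}

\begin{theorem}\label{second-theorem}
Let $q,q'\in\Gamma$ and $t,t'\in[\tau,T]$, and suppose $|b(q,\theta,t)|\le s_0$. Then
\[
 b(q',\theta-1,t')\le b(q,\theta,t)+C\bigl(\dist(q,q')^2+|t-t'|\bigr).
\]
\end{theorem}

\begin{proof}
Since $b$ is bounded for $\theta$ in a bounded range and is Lipschitz in $t$, we may assume that $t'=t$ and that $d=\dist(q,q')>0$ is small. We work with $u^\eps$ for $\eps\le d$ and then let $\eps\to0$.

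Let $R=c_0d$. We choose the constant $c_0$ so small that the number $\kappa$ in Lemma~\ref{cap-lemma}, with $3R$ in place of $R$, satisfies $3\kappa R\le1/20$. Let $k=c_0/80$. By Theorem~\ref{tilt-theorem}, there is a number $\lambda>0$ with $\lambda\le Cd$ such that
\begin{equation}\label{tilt-used}
 |\partial_qu^\eps|\le k(|\nabla_yu^\eps|+\lambda)\qquad\text{where $r\le2R$ and $|u^\eps|\le3s_0$}.
\end{equation}

{\bf Step 1: transporting a slice.}
For $\tilde q$ within distance $2d$ of $q$, traverse the geodesic of $\Gamma$ from $q$ to $\tilde q$ in unit time, with velocity $\dot q$. Keeping $t$ fixed, move the points $(r,\theta)$ simultaneously with velocity
\[
 V=-\chi(u^\eps)\,\frac{(\dot q\cdot\partial_qu^\eps)\,\nabla_yu^\eps}{|\nabla_yu^\eps|^2+\lambda^2}.
\]
Here $\chi$ is a cutoff function, equal to $1$ on $[-2s_0,2s_0]$ and supported in $[-3s_0,3s_0]$. Because $u^\eps_\theta>0$ at $r=0$, the vectorfield $V$ is smooth in the coordinates $(r,\theta)$ down to $r=0$, and it is tangent to $\{r=0\}$.

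By~\eqref{tilt-used}, $|V|\le4kd=R/20$ in the metric $dr^2+r^2d\theta^2$. We thus obtain embeddings
\[
 \varphi_{\tilde q}:[0,R]\times\RR\to[0,2R]\times\RR
\]
that depend continuously on $\tilde q$, preserve $\{r=0\}$, and change $\theta$ by less than $1/10$ on $\{r=R\}$. Where $\chi(u^\eps)=1$, the derivative of $u^\eps$ along the motion has absolute value
\[
 |\dot q\cdot\partial_qu^\eps|\,\frac{\lambda^2}{|\nabla_yu^\eps|^2+\lambda^2}\le4dk\lambda\le Cd^2.
\]

{\bf Step 2: a barrier.}
Let $\sigma$ be a regular value of $u^\eps(q,\cdot,\cdot,t)$ with $|\sigma|\le\frac32s_0$. The level set for $\sigma$ is compact and meets $\{r=0\}$ exactly once. So it contains an arc $\omega$ that starts on $\{r=0\}$ and first reaches $\{r=R\}$ at a point $(R,\theta')$. We claim that, for $q''\in\{q,q'\}$,
\begin{equation}\label{trap}
 b^\eps(q'',\theta'-\tfrac12,t)\le\sigma+C_4d^2,\qquad
 b^\eps(q'',\theta'+\tfrac12,t)\ge\sigma-C_4d^2.
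\end{equation}
By symmetry, it suffices to prove the first inequality.

Let $W$ be the set in Lemma~\ref{cap-lemma} with center $(q'',t)$. By Step~1 and the bound on $u^\eps_t$,
\begin{equation}\label{on-arc}
 |u^\eps(\tilde q,\cdot,\cdot,\tilde t)-\sigma|\le Cd^2\qquad\text{on $\varphi_{\tilde q}(\omega)$, for $(\tilde q,\tilde t)\in W$}.
\end{equation}
The arc $\omega$ divides $[0,R]\times\RR$ into two closed regions. Let $D$ be the one that contains the points with $\theta$ large. Put $a=\theta'-\frac\pi2-\frac14$ and
\[
 \Omega=\{(\tilde q,\tilde t,r,\theta):(\tilde q,\tilde t)\in W,\ (r,\theta)\in\varphi_{\tilde q}(D),\ |\theta-a|\le\tfrac\pi2+\tfrac1{10}\}.
\]
The image of $D\cap\{r=R\}$ lies in $\{\theta>\theta'-\frac1{10}\}$, so it does not meet $\Omega$. The function $f=r\cos(\theta-a)+\kappa r^2$ is nonpositive where $r=0$ and where $|\theta-a|=\frac\pi2+\frac1{10}$. Therefore $\partial\Omega\cap\{f>0\}$ lies in the union of the arcs $\varphi_{\tilde q}(\omega)$. By~\eqref{on-arc} and Lemma~\ref{cap-lemma},
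\[
 u^\eps(q'',\cdot,\cdot,t)\le\sigma+Cd^2\qquad\text{on }\varphi_{q''}(D)\cap\{r>0,\ |\theta-a|<\pi/2\}.
\]
Let $(0,\theta_0)$ be the endpoint of $\varphi_{q''}(\omega)$ on $\{r=0\}$. If $\theta'-\frac12>\theta_0$, then the points $(r,\theta'-\frac12)$ with small $r>0$ lie in the displayed set, and we let $r\to0$. If $\theta'-\frac12\le\theta_0$, we use~\eqref{on-arc} and the monotonicity of $b^\eps$. This proves~\eqref{trap}.

{\bf Step 3: conclusion.}
By Sard's theorem, we can choose $\sigma$ so that
\[
 C_4d^2<\sigma-b^\eps(q,\theta,t)<2C_4d^2.
\]
The second inequality of~\eqref{trap}, at $q$, shows that $\theta<\theta'+\frac12$. The first inequality, at $q'$, then gives
\[
 b^\eps(q',\theta-1,t)\le b^\eps(q',\theta'-\tfrac12,t)\le b^\eps(q,\theta,t)+3C_4d^2.\qedhere
\]
\end{proof}

\section{The Size of the Singular Set}\label{size-section}

We now finish the proof of Theorem~\ref{main-theorem}. Each flow is classical for a short time, so it suffices to work on the intervals $[\tau,T]=[1/i,i]$. By Theorem~\ref{existence-theorem}, it suffices to estimate the sets $\mathcal S_s$.

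For each integer $j$, let $g_j(q,t)=b(q,j,t)$ and
\[
 E_j=\{(q,t)\in\Gamma\times[\tau,T]:b(q,j-1,t)=b(q,j,t)\in[-s_0,s_0]\}.
\]
These sets are compact. Only finitely many are nonempty, because $b-\theta/2\pi$ is bounded for $t\le T$. An interval of length $\pi$ contains two consecutive integers, so
\begin{equation}\label{cover}
 \mathcal S_s\cap\{\tau\le t\le T\}\subset\bigcup_j\bigl(E_j\cap\{g_j=s\}\bigr)\qquad(|s|\le s_0).
\end{equation}
Applying Theorem~\ref{second-theorem} twice, with the points interchanged, gives
\begin{equation}\label{flat}
 |g_j(q,t)-g_j(q',t')|\le C\bigl(\dist(q,q')^2+|t-t'|\bigr)\qquad\text{on }E_j.
\end{equation}

\begin{proof}[Proof of Assertion~\eqref{main-2}]
Cover $\Gamma\times[\tau,T]$ by at most $Cr^{-(m+1)}$ closed parabolic balls of radius $r$. Let $N_s(r)$ be the number of these balls that meet the right side of~\eqref{cover}. By~\eqref{flat}, each ball is counted for a set of $s$ of measure at most $Cr^2$. Hence
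\[
 \int_{-s_0}^{s_0}r^{m-1}N_s(r)\,ds\le C.
\]
Let $r=1/\ell$ with $\ell\to\infty$. By Fatou's lemma, $\liminf r^{m-1}N_s(r)<\infty$ for almost every $s$. For such $s$, the set in~\eqref{cover} has finite $\Hp^{m-1}$ measure.
\end{proof}

\begin{proof}[Proof of Assertion~\eqref{main-3}]
The set of boundary singular times is closed because $\Gamma$ is compact. Fix $t$ and $j$, let $E=\{q:(q,t)\in E_j\}$, and let $g=g_j(\cdot,t)$. By~\eqref{cover} and Fubini's theorem, it suffices to show that $g(E)$ has measure zero.

By~\eqref{flat}, $g$ maps $\Hh^2$-null subsets of $E$ to null sets. This settles the case $m\le2$. If $m=3$, it allows us to consider only the density points of $E$, and we argue as in the $C^{1,1}$ Sard theorem~\cite{Ba}. Let $q$ be a density point and $\ell$ a positive integer. Any $q'\in E$ close enough to $q$ can be joined to $q$ by a chain in $E$ with $\ell$ steps, each of length at most $3\dist(q,q')/\ell$. By~\eqref{flat},
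\[
 |g(q)-g(q')|\le9C\dist(q,q')^2/\ell.
\]
The Vitali covering lemma now shows that the image of the density points has measure at most $C'/\ell$. Let $\ell\to\infty$.
\end{proof}

\section{Examples}\label{example-section}

\begin{theorem}\label{example-theorem}
For each $m\ge1$, there is a transverse family $M_s$ in a flat $(m+1)$-dimensional torus with the following property. For every $s$, every standard Brakke flow $M(\cdot)$ with boundary $\Gamma$ and $M(t)\rightharpoonup M_s$ as $t\to0$ satisfies
\[
 \Hp^{m-1}(\Sing M(\cdot))>0.
\]
\end{theorem}

\begin{proof}
Let $N=\mathbf T^{m-1}\times(\RR^2/10\ZZ^2)$ and $\Gamma=\mathbf T^{m-1}\times\{(0,0),(1,0)\}$. For $|s|<\frac12$, let $M_s$ be the product of $\mathbf T^{m-1}$ with the union of the circle of radius $2+s$ about the origin and the arc
\[
 \{(x,\,sx(1-x)):0\le x\le1\}.
\]
The arc lies in the closed unit disk. The classical flow of the circle reaches radius $1$ at time $t_s=((2+s)^2-1)/2$.

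Apply the avoidance principle \cite[Theorem~20.1]{W21} with slightly larger and slightly smaller shrinking cylinders. For $t<t_s$, the flow $M(\cdot)$ splits into two disjoint parts, one of which is supported on the classical flow of the cylinder. That part has no boundary and starts with multiplicity one. It is unit-regular, so it cannot vanish, and it equals the classical flow. Thus every tangent flow at a point of
\[
 \mathbf T^{m-1}\times\{(1,0)\}\times\{t_s\}
\]
contains a full plane. All these points are singular.
\end{proof}

\begin{remark}\label{crossing-remark}
{\rm
Let $m\ge2$. In $\RR^{m+1}$, take a flat $m$-disk together with a large round sphere that encloses it and whose center is not on the axis of the disk. This surface is two-sided. The sum of the non-moving disk and the shrinking sphere is a standard Brakke flow. The sphere sweeps across $\Gamma$ during an interval of time. The boundary singular set is the graph over $\Gamma$ of a smooth, nonconstant time function, and so it has parabolic dimension $m$. The same happens for all nearby initial surfaces. Thus Assertion~\eqref{main-2} of Theorem~\ref{main-theorem} cannot hold for all standard flows.
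}
\end{remark}

\end{document}
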